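\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newtheorem*{main}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
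\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\dpr}{^{\prime\prime}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Ultrapowers of $q$-deformed Araki--Woods algebras]{Rigidity for ultrapowers of $q$-deformed Araki--Woods algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<|q|<1$ and let $(H_\R,U_t)$ be an orthogonal representation of $\R$ which has no isolated eigenvalue of finite multiplicity, for instance a weakly mixing one. We prove that every isomorphism between the ultrapowers of two such $q$-Araki--Woods factors is, up to an inner automorphism, a second quantization on the subalgebras associated with the ultraproduct representations. Thus the ultrapower of $\Gamma_q(H_\R,U_t)\dpr$ remembers both $q$ and the spectrum of $U$, and it is never the ultrapower of a free Araki--Woods factor. For generic representations, $q$ and the spectrum are complete invariants of elementary equivalence.
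\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a von Neumann algebra with a faithful normal state $\varphi$, and let $\omega$ be a free ultrafilter on $\N$. Approximate relations in $M$ become exact in the ultrapower $M^\omega$ \cite{Oc85,AH12}. For instance, the central sequence algebra and the bicentralizer are
$$M_\omega=M'\cap (M^\omega)_{\varphi^\omega},\qquad \mathrm B(M,\varphi)=((M^\omega)_{\varphi^\omega})'\cap M .$$
Both formulas use the position of $M$ inside $M^\omega$. Without this position, $M^\omega$ is a much coarser invariant than $M$: every separable $\rm II_1$ factor has an ultrapower in common with continuum many others \cite{FHS11}. It is a basic problem to decide what the isomorphism class of $M^\omega$ remembers about $M$. Uncountably many ultrapowers of $\rm II_1$ factors were first distinguished in \cite{BCI15}, by means of central sequences. Full factors were treated only later, in \cite{CIKE22} and in Peterson's work \cite{Pe26} on property (T) factors.

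We study this problem for Hiai's $q$-deformed Araki--Woods algebras $\Gamma_q(H_\R,U_t)\dpr$ \cite{Hi02}. They include the $q$-Gaussian algebras \cite{BS90,BKS96} (when $U$ is trivial) and Shlyakhtenko's free Araki--Woods factors \cite{Sh97} (when $q=0$). The following is known about their isomorphism classes.
\begin{itemize}
\item If $\dim H_\R<\infty$ and $|q|$ is small enough, the algebra is isomorphic to the free one \cite{GS12,Ne13}.
\item This fails for $q$-Gaussian algebras in infinitely many variables \cite{Ca22}, and for a large class of infinite dimensional representations \cite{DT25}.
\item Ding and Yang proved that the $q$-Gaussian factors in infinitely many variables are pairwise non-isomorphic \cite{DY26}.
\item For each $q$, Isono constructed continuum many non-isomorphic $q$-Araki--Woods factors of type $\rm III_1$ with the same $\tau$-invariant \cite{Is26}.
\end{itemize}
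These non-isomorphism results use ideals of operators on $\rL^2(M)$ or intertwining in continuous cores. They do not apply to isomorphisms of ultrapowers, which need not respect $M$ in any way.

Our starting point is the intermediate subalgebra
\begin{equation}\label{intermediate}
M=\Gamma_q(H_\R,U_t)\dpr\ \subset\ \Gamma_q((H_\R)_{U,\omega},U_\omega)\dpr\ \subset\ M^\omega
\end{equation}
associated with the ultraproduct representation. Houdayer and Isono \cite{HI20} introduced it to solve Connes' bicentralizer problem for $M$, a problem which has since been solved in general \cite{HM26}. The definition of this subalgebra refers to the Fock space. We show that for $q\neq0$ it is nevertheless determined, up to unitary conjugacy, by the abstract von Neumann algebra $M^\omega$.

All representations are on separable spaces, apart from their ultraproducts. If $U_t=A^{\ri t}$, we write $\sigma(U)$ and $\sigma_\ess(U)$ for the spectrum and the essential spectrum of $\log A$. We call $U$ \emph{essential} if $\sigma(U)=\sigma_\ess(U)\neq\emptyset$. Nonzero representations which are weakly mixing, or of infinite multiplicity, are essential. One has $\sigma_\ess(U)\ne\emptyset$ as soon as the weakly mixing part of $U$ is nonzero.

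\begin{main}
Let $q,q'\in(-1,1)$ with $q\neq0$. Let $(H_\R,U_t)$ and $(H'_\R,U'_t)$ be strongly continuous orthogonal representations such that $\sigma_\ess(U)\neq\emptyset$ and $U'$ is essential. Put $M=\Gamma_q(H_\R,U_t)\dpr$ and $N=\Gamma_{q'}(H'_\R,U'_t)\dpr$, and let $\theta\colon M^\omega\to N^\omega$ be any $\ast$-isomorphism.

Then $q=q'$, and there are a unitary $u\in N^\omega$ and an orthogonal equivalence of representations $V\colon (H_\R)_{U,\omega}\to (H'_\R)_{U',\omega}$ such that $\Ad u\circ\theta$ preserves the ultrapowers of the vacuum states and restricts to the second quantization
$$\Gamma_q(V)\colon\Gamma_q((H_\R)_{U,\omega},U_\omega)\dpr\to\Gamma_q((H'_\R)_{U',\omega},U'_\omega)\dpr .$$
\end{main}

\begin{maincor}
\begin{enumerate}[\rm(1)]
\item Let $U,U'$ be essential and let $(q,q')\neq(0,0)$. If $\Gamma_q(H_\R,U_t)\dpr$ and $\Gamma_{q'}(H'_\R,U'_t)\dpr$ have isomorphic ultrapowers, then $q=q'$ and $\sigma(U)=\sigma(U')$.
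\item If $q\neq0$ and $\sigma_\ess(U)\neq\emptyset$, then the ultrapower of $\Gamma_q(H_\R,U_t)\dpr$ is not isomorphic to the ultrapower of any free Araki--Woods factor or free group factor.
\end{enumerate}
\end{maincor}

For trivial representations, this extends the theorem of Ding and Yang from the factors to their ultrapowers. For an example of type III, let $U$ have simple Lebesgue spectrum on $[-r,r]$. As $q\neq0$ and $r>0$ vary, we get full, strongly solid factors of type $\rm III_1$ which all have the same $\tau$-invariant \cite{HI20,Is26}, and no two of them have isomorphic ultrapowers. In Section \ref{section:converse} we show that item (1) has a generic converse. We do not know whether the converse holds for all essential representations.

Let us describe the proof. Averages of the maps $a\mapsto W_q(\xi)^*aW_q(\xi)$ converge in norm to the operator $\sum_l q^lP_l$ on the Fock space. This goes back to \cite{BKS96,Sn03,BCKW22} and is also used in \cite{DY26}. We combine it with an approximate $q$-commutation relation in matrix norm, and define an abstract notion of first chaos. The main new fact is that two such subspaces are conjugate as soon as they are close. A connectedness argument then carries a given chaos along the whole of Popa's malleable deformation, although this deformation is discontinuous on the ultrapower. The resulting cocycle can be untwisted. This last step is modelled on \cite{Po05}, and deformation/rigidity methods were used in ultraproducts before in \cite{Pe26}.

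{
  \hypersetup{linkcolor=black}
  \tableofcontents
}

\section{Preliminaries}

Inner products are linear in the second variable, and the ultrafilter $\omega$ is fixed throughout.

\subsection*{Spectral subspaces}

Let $Q$ be a von Neumann algebra with a faithful normal positive functional $\varphi$. We regard $Q$ as a subspace of $\rL^2(Q)$, with $\langle a,b\rangle=\varphi(a^*b)$ and norm $\|\cdot\|_\varphi$. The operator norm is $\|\cdot\|_\infty$. For a subspace $K\subset\rL^2(Q)$, we denote by $K[s]$ and $K(R)$ its intersections with the spectral subspaces of $\log\Delta_\varphi$ for $\{s\}$ and $[-R,R]$. Thus $Q[s]=\{a\mid\sigma^\varphi_t(a)=e^{\ri st}a\}$, and $Q[0]=Q_\varphi$ is the centralizer. For all $b\in Q$ we have
\begin{align}
&\varphi(ab)=e^s\varphi(ba)&&(a\in Q[s]),\label{kms}\\
&\|ba\|_\varphi\le e^{R/2}\|a\|_\infty\|b\|_\varphi,\qquad \|a^*\|_\varphi\le e^{R/2}\|a\|_\varphi&&(a\in Q(R)).\label{window}
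\end{align}
We will use \eqref{window} without comment. By the mean ergodic theorem, the projection onto $\rL^2(Q)[s]$ maps the unit ball of $Q$ into that of $Q[s]$.

For $n$-tuples $x=(x_j)$ and $y=(y_j)$ in $Q$, put
$$\langle x,y\rangle_\av=\frac1n\sum_j\langle x_j,y_j\rangle,\qquad \|x\|_\av=\langle x,x\rangle_\av^{1/2},\qquad \Phi_{x,y}(a)=\frac1n\sum_jx_j^*ay_j ,$$
and $\Phi_x=\Phi_{x,x}$. Operations such as $x^*$ or $axb$ are performed entrywise. A tuple of vectors $(x_j)$ in a Hilbert space is \emph{$b$-Bessel} if $\|\sum_j\lambda_jx_j\|^2\le b^2\sum_j|\lambda_j|^2$ for all scalars $\lambda_j$.

\subsection*{Ultraproduct von Neumann algebras}

Let $(Q,\varphi)=(Q_k,\varphi_k)^\omega$ be an Ocneanu ultraproduct. Then $\rL^2(Q)$ is a subspace of the Hilbert space ultraproduct of the $\rL^2(Q_k)$. We need the following facts from \cite[Section 4]{AH12}.
\begin{itemize}
\item The modular group of $\varphi$ acts coordinatewise.
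\item A bounded sequence with $a_k\in Q_k(R)$ defines an element of $Q(R)$. Every element of $Q(R)$ has a representative with $a_k\in Q_k(R+1)$, whose bound depends only on $R$ and on the norm of the element.
\item $Q_\varphi$ consists of the classes of bounded sequences with $\|a_k\varphi_k-\varphi_ka_k\|\to0$, or equivalently $\|a_k\varphi_k^{1/2}-\varphi_k^{1/2}a_k\|\to0$. Its projections lift to projections, and its contractions lift to contractions in $Q_k(1)$.
\end{itemize}
The last two lifting statements for spectral subspaces follow by convolution with a suitable kernel. The ultrapower of a factor of type $\rm III_\lambda$, $0<\lambda\le1$, is a factor of the same type, and for $\lambda=1$ all its faithful normal states are unitarily conjugate \cite[Theorems 6.11 and 4.20]{AH12}. We usually write $\varphi$ instead of $\varphi^\omega$.

A state preserving inclusion with expectation $(D,\psi)\subset(\widetilde D,\psi)$ of algebras with separable predual is \emph{existentially closed} \cite{GH21} if the diagonal embedding of $D$ into some ultrapower extends to a state preserving embedding of $\widetilde D$ with expectation.

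\subsection*{$q$-deformed Araki--Woods algebras}

We follow the conventions of \cite{HI20}. Let $H=H_\R\otimes_\R\C$, with conjugation $I$, and put $T=IA^{-1/2}$. Let $\cF_q(H)$ be the $q$-Fock space with vacuum $\Omega$, let $P_l$ be the projection onto the tensors of length $l$, and put $\Psi_q=\sum_{l\ge0}q^lP_l$. The left and right creation operators satisfy
\begin{equation}\label{ccr}
\ell(\xi)^*\ell(\eta)=\langle\xi,\eta\rangle+q\,\ell(\eta)\ell(\xi)^*,\qquad
\ell(\xi)^*r(\eta)=\langle\xi,\eta\rangle\Psi_q+r(\eta)\ell(\xi)^* .
\end{equation}
By \cite[Proposition 1]{Sn03}, there is a constant $c_q$ such that for every $b$-Bessel tuple $(\xi_j)$ in $H$,
\begin{equation}\label{row}
\big\|[\ell(\xi_1)\ \cdots\ \ell(\xi_n)]\big\|\le c_qb,\qquad \big\|[r(\xi_1)\ \cdots\ r(\xi_n)]\big\|\le c_qb .
\end{equation}
The algebra $M=\Gamma_q(H_\R,U_t)\dpr$ is generated by the operators $W_q(\xi)=\ell(\xi)+\ell(T\xi)^*$. The modular group of the vacuum state is the second quantization of $U_{-t}$, and the modular conjugation restricts to $I$ on $H$. If $\eta\in H$ has compact spectral support, then right multiplication by $W_q(\eta)$ is the operator $W_q^r(\eta)=r(\eta)+r(T^*\eta)^*$.

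Suppose that $\dim H_\R\geq2$. By \cite{KSW23}, $M$ is a factor, and its type depends on the closed subgroup of $\R$ generated by $\sigma(U)$. It is $\rm II_1$, $\rm III_\lambda$ or $\rm III_1$ according as this subgroup is $\{0\}$, $(\log\lambda)\Z$ or $\R$. In the first case the vacuum state is the trace, and in the second case its modular group has period $2\pi/|\log\lambda|$.

The space $H_{U,\omega}=(H_\R)_{U,\omega}\otimes_\R\C$ is the closure, in the ultrapower of $H$, of the sequences with uniformly bounded norm and spectral support. The inclusions \eqref{intermediate} are given by $W_q((\xi_k)_\omega)=(W_q(\xi_k))_\omega$, and they are state preserving with expectation \cite[Theorem 3.4]{HI20}.

\section{$q$-chaoses and ultraproducts}

In this section and the next, we fix $q$ with $0<|q|<1$. We begin by listing the properties of the subspace $H_{U,\omega}\subset\rL^2(M^\omega)$ that we will need.

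\begin{df}
Let $\varphi$ be a faithful normal state on $Q$. A closed subspace $K\subset \rL^2(Q)$ is a \emph{$q$-chaos} if there are a selfadjoint operator $\Gamma\in\B(\rL^2(Q))$ and constants $(C_R)_{R\ge0}$ with the following properties.
\begin{enumerate}[(C1)]
\item $\Gamma1=1$, $K=\ker(\Gamma-q)$, and $\Gamma$ has norm at most $q^2$ on $(\C1\oplus K)^\perp$.
\item $K(R)$ is a selfadjoint subspace of $Q$, on which $\|\cdot\|_\infty\le C_R\|\cdot\|_\varphi$.
\item For all $n$ and all $1$-Bessel $n$-tuples $x,y$ in $K(R)$,
\begin{enumerate}[(a)]
\item $\big\|\Phi_x(1)-\|x\|_\av^2\big\|_\infty\le C_Rn^{-1/2}$;
\item $\|\Phi_{x,y}-\langle x,y\rangle_\av\Gamma\|_{\B(\rL^2(Q))}\le C_Rn^{-1/2}$;
\item the matrix with entry $x_iy_j-qy_jx_i$ in row $j$ and column $i$ has norm at most $C_Rn^{1/2}$ in $\bM_n(Q)$.
\end{enumerate}
\item $K[s]$ is infinite dimensional for some $s\in\R$.
\end{enumerate}
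An infinite orthonormal sequence $(c_j)$ in $K[s]$ is called a \emph{frame} of frequency $s$.
\end{df}

By homogeneity, (C3) also applies to $b$-Bessel tuples, and hence to adjoint tuples, with larger constants. By (C3)(b), $\Gamma$ is the norm limit of the maps $\Phi_{(c_1,\dots,c_n)}$. So $\Gamma$ commutes with $\Delta_\varphi^{\ri t}$, and any frame determines $\Gamma$ and $K$.

We will also consider $q$-chaoses $K$ on corners $pQp$, where $p\in Q_\varphi$ is a projection and the state is $\varphi(p)^{-1}\varphi$. We then extend $\Gamma$ to $\rL^2(Q)$ by $\Gamma(a)=\Gamma(pap)$, and we write $e_K$ for the projection of $\rL^2(Q)$ onto $K$. The eigenvalues $1$ and $q$ of $\Gamma$ are still isolated, with eigenspaces $\C p$ and $K$. Two $q$-chaoses $K$ on $pQp$ and $K'$ on $p'Qp'$ are \emph{conjugate} if $K=wK'w^*$ for some $w\in Q_\varphi$ with $w^*w=p'$ and $ww^*=p$.

\begin{lem}\label{unique lemma}
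Let $K,K'$ be $q$-chaoses on $pQp$ and $p'Qp'$, and let $(c'_j)$ be a frame of $K'$. Suppose that $w\in Q_\varphi$ satisfies $w^*w=p'$, $ww^*=p$ and $wc'_jw^*\in K$ for all $j$. Then $wK'w^*=K$, and $w$ is unique up to a scalar.
\end{lem}
\begin{proof}
The sequence $(wc'_jw^*)$ is a frame of both $K$ and $wK'w^*$, so these spaces coincide. For uniqueness we may assume that $K=K'$. Put $y=(c'_1,\dots,c'_n)$ and $x=wyw^*$. Then $\Phi_{x,y}(w)=w\Phi_y(1)\to w$ as $n\to\infty$. By (C3)(b) we get $\|\Gamma w\|_\varphi\ge\|w\|_\varphi$, and so $w\in\C p$ by (C1).
\end{proof}

\begin{prop}\label{fock prop}
Let $M=\Gamma_q(H_\R,U_t)\dpr$ and assume that $\sigma_\ess(U)\neq\emptyset$. Then $H_{U,\omega}$ is a $q$-chaos on $M^\omega$.
\end{prop}
\begin{proof}
We first work on the Fock space. Let $(\xi_j)$ and $(\eta_j)$ be $2$-Bessel $n$-tuples in $H$ with spectral support in $[-R-1,R+1]$, and let $C$ denote constants depending only on $q$ and $R$. The images of these tuples under $T$ and $T^*$ are $C$-Bessel. By \eqref{row}, a sum of $n$ products has norm at most $C\sqrt n$ if its terms begin with creation operators, or end with annihilation operators, from one of these tuples, and the other factors have norm at most $C$. Expanding the products and using \eqref{ccr}, we obtain
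\begin{align*}
\Big\|\sum_j\big(W_q(\xi_j)^*W_q(\xi_j)-\|\xi_j\|^2\big)\Big\|&\le C\sqrt n,\\
\Big\|\sum_j\big(W_q(\xi_j)^*W_q^r(\eta_j)-\langle\xi_j,\eta_j\rangle\Psi_q\big)\Big\|&\le C\sqrt n .
\end{align*}
Next expand $W_q(\xi_i)W_q(\eta_j)-qW_q(\eta_j)W_q(\xi_i)$ into eight terms. Two of them combine to
$$\ell(T\xi_i)^*\ell(\eta_j)-q\,\ell(\eta_j)\ell(T\xi_i)^*=\langle T\xi_i,\eta_j\rangle,$$
and this scalar matrix has norm at most $C$. Each of the other six contains the factor $\ell(\xi_i)$ or the factor $\ell(T\eta_j)^*$. By \eqref{row}, in the first case all rows of the corresponding matrix have norm at most $C$, and in the second case all its columns do. So the whole matrix has norm at most $C\sqrt n$.

These estimates pass to the ultrapower. They give (C3) for $K=H_{U,\omega}$, with $\Gamma$ the restriction of $(\Psi_q)_\omega$. Approximate eigenvectors for a point of $\sigma_\ess(U)$ give (C4). In particular $(\Psi_q)_\omega$ leaves $\rL^2(M^\omega)$ invariant, being a norm limit of operators which do. The eigenspace of $\Gamma$ for $q$ consists of the vectors of $\rL^2(M^\omega)$ which have a representative in $H$, and this is $H_{U,\omega}$. Now (C1) and (C2) are clear.
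\end{proof}

A chaos involves only uniform estimates, and so it extends to existentially closed extensions.

\begin{lem}\label{extension lemma}
Let $(D,\psi)\subset(\widetilde D,\psi)$ be existentially closed, and let $K$ be a $q$-chaos on $pD^\omega p$ with frame $(c_j)$. Then $(c_j)$ is a frame of a unique $q$-chaos $\widetilde K$ on $p\widetilde D^\omega p$, and $\widetilde K\cap\rL^2(D^\omega)=K$.
\end{lem}
\begin{proof}
Let $(a_m)$ be a sequence of elements of $\widetilde D^\omega$ with compact spectral support which includes $p$ and all $c_j$. For each $m$, choose a representative $(a_{m,k})_k$ with uniformly bounded norm and spectral support. Choose it in $D$ when $a_m$ is $p$ or some $c_j$.

Fix $k$, embed $\widetilde D$ in an ultrapower of $D$, and lift the elements $a_{m,k}$. We obtain $b_{m,k}\in D$, with norm and spectral support bounded independently of $k$, such that:
\begin{itemize}
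\item $b_{m,k}=a_{m,k}$ when $a_m$ is $p$ or some $c_j$;
\item the $\ast$-moments of order at most $k$ of the families $(\sigma_t^\psi(a_{m,k}))$ and $(\sigma_t^\psi(b_{m,k}))$ differ by at most $1/k$, where $m\le k$ and $t$ runs through the first $k$ rationals.
\end{itemize}
Let $B\subset\widetilde D^\omega$ be the von Neumann algebra generated by all $\sigma_t^\psi(a_m)$. Then $\sigma_t^\psi(a_m)\mapsto\sigma_t^\psi((b_{m,k})_\omega)$ defines a state preserving embedding $\iota\colon B\to D^\omega$ with expectation, which fixes $p$ and all $c_j$.

The space $\rL^2(p\iota(B)p)$ is invariant under the maps $\Phi_{(c_1,\dots,c_n)}$, so it reduces $\Gamma$. Therefore $(c_j)$ is a frame of a $q$-chaos on $pBp$, with the same constants as $K$. Every countable subset of $\rL^2(\widetilde D^\omega)$ lies in such a space $\rL^2(B)$. Hence the maps $\Phi_{(c_1,\dots,c_n)}$ converge in norm on $\rL^2(p\widetilde D^\omega p)$, and their limit satisfies (C1)--(C4).
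\end{proof}

To apply this lemma we use the following form of the Weyl--von Neumann theorem.

\begin{lem}\label{weyl lemma}
Let $(H_\R,U_t)$ and $(L_\R,V_t)$ be representations with $\sigma(V)\subset\sigma_\ess(U)$. There are isometries $S_k\colon L_\R\to H_\R$ such that $S_k^*\to0$ strongly and $\|U_tS_k-S_kV_t\|\le2|t|/k$ for all $t\in\R$.
\end{lem}
\begin{proof}
Apply an odd step function to the generator of $V$. After this perturbation, of norm at most $1/k$, we may assume that $V$ is a direct sum of representations of dimension one or two with eigenvalues in $\sigma_\ess(U)$. We embed the summands one after the other using approximate eigenvectors of $\log A$, with error at most $2^{-i}/k$ for the $i$th summand. These vectors can be taken orthogonal to the previous ones and to the first $k$ vectors of a fixed basis of $H_\R$.
\end{proof}

\begin{lem}\label{ec lemma}
Let $N=\Gamma_{q'}(H'_\R,U'_t)\dpr$ and $\widetilde N=\Gamma_{q'}(H'_\R\otimes\ell^2(\N),U'_t\otimes1)\dpr$, where $q'\in(-1,1)$. Assume that $U'$ is essential, or that $q'=0$ and $\dim H'_\R\ge2$. Then the inclusion $N\subset\widetilde N$ given by the first copy of $H'_\R$ is existentially closed.
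\end{lem}
\begin{proof}
If $U'$ is essential, Lemma \ref{weyl lemma} embeds $H'_\R\otimes\ell^2(\N)$ equivariantly in $(H'_\R)_{U',\omega}\ominus H'_\R$, and we conclude by \eqref{intermediate}.

If $q'=0$, then $\widetilde N$ is the free product of countably many copies of $N$. So it is contained in $N\ast\rL(\Z)$, with expectation. The vacuum state of $N$ has trivial bicentralizer: in type $\rm III_1$ this is \cite{Ho08}, and in the other cases its centralizer is irreducible \cite[Th\'eor\`eme 4.2.6]{Co72}. By \cite[Theorem A]{HM25}, this implies that $N\subset N\ast\rL(\Z)$ is existentially closed.
\end{proof}

\section{Two key lemmas}

\subsection*{A lemma for close chaoses}

Let $\varphi$ be a faithful normal positive functional on $Q$. Let $K$ and $K'$ be $q$-chaoses on $pQp$ and $p'Qp'$ with the same constants $(C_R)$, and with operators $\Gamma$ and $\Gamma'$. Let $(c'_j)$ be a frame of $K'$ of frequency $s$. For $u\in\cU(Q_\varphi)$, put
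$$d_n(u)=\Big(\frac1n\sum_{j\le n}\dist(uc'_ju^*,K)^2\Big)^{1/2},\qquad d(u)=\sup_j\dist(uc'_ju^*,K).$$

\begin{lem}\label{key lemma1}
Assume that $\varphi(p)=1$ and $1/2\le\varphi(p')\le2$. There are $\delta_0>0$ and $n_0\in\N$, depending only on $q$, $s$ and $(C_R)$, with the following property. If $d_n(u)\le\delta_0$ for some $u\in\cU(Q_\varphi)$ and some $n\ge n_0$, then $K$ and $K'$ are conjugate.
\end{lem}
\begin{proof}
Constants denoted by $C$ depend only on $q$, $s$ and $(C_R)$. Those denoted by $C(m)$ may also depend on an integer $m$, which will be fixed at the end.

Suppose that $d_n(u)\le\delta$ and $\varepsilon:=n^{-1/2}\le\delta$, where $\delta$ is small. Replacing $K'$ by $uK'u^*$, we may assume that $u=1$. Put
$$y=(c'_1,\dots,c'_n),\qquad x=e_K(y),\qquad\xi=y-x,\qquad\Theta=\Phi_{x,y}.$$
The tuples $x,y$ lie in $Q[s]$ and are $2$-Bessel, their entries have operator norm at most $C$, and $\|\xi\|_\av\le\delta$. Put $\kappa=\|x\|_\av^2$, so that $1/4\le\kappa\le2$.

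\begin{claim}\label{claim1}
We have $\|p-p'\|_\varphi+|\kappa-1|+d(1)\le C\delta$.
\end{claim}
\begin{proof}[Proof of Claim]
For $a\in Q(|s|)$ we have $\|\Phi_x(a)-\Phi_y(a)\|_\varphi\le C\delta\|a\|_\infty$. Taking $a=1$ gives $\|\kappa p-p'\|_\varphi\le C\delta$ by (C3)(a). Squaring gives $\|\kappa^2p-p'\|_\varphi\le C\delta$. Hence $|\kappa-1|\le C\delta$ and $\|p-p'\|_\varphi\le C\delta$. Taking $a=c'_j$, for any $j\in\N$, gives $\|(\Gamma-q)c'_j\|_\varphi\le C\delta$ by (C3)(b). So $\dist(c'_j,K)\le C\delta$.
\end{proof}

In particular, as operators on $\rL^2(Q)$,
\begin{equation}\label{powers}
\|\Phi_x^m-\Gamma^m\|+\|\Phi_y^m-\Gamma'^m\|\le C(m)\delta .
\end{equation}
We cannot compare $\Theta$ and $\Gamma$ in this way, since $\xi$ is not small in operator norm. The next claim is a substitute.

\begin{claim}\label{claim2}
If $\delta$ is small enough, depending on $m$, then $\|(\Theta^m-\Gamma^m)a\|_\varphi\le3q^{2m}\|a\|_\varphi$ for all $a\in Q[r]$, where $r=\pm s$.
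\end{claim}
\begin{proof}[Proof of Claim]
We have $\Theta^m(a)=n^{-m}\sum_Jx_J^*ay_J$, where $J$ runs through the words of length $m$ and $x_J,y_J$ are the corresponding products. By \eqref{kms}, the adjoint of $\Theta^m$ is $b\mapsto e^{-ms}n^{-m}\sum_Jx_Jby_J^*$. Similar formulas hold for $\Phi_x^m$. So $E=\Theta^m-\Phi_x^m$ satisfies
$$\|Ea\|_\varphi+\|E^*a\|_\varphi\le C(m)\delta\|a\|_\infty\qquad(a\in Q).$$
All these maps preserve $\rL^2(Q)[r]$. Take $a,b\in Q[r]$ with $\|a\|_\varphi=\|b\|_\varphi=1$, and let $L\ge1$. Put $a_1=a1_{(L,\infty)}(|a|)$ and $b_1=b1_{(L,\infty)}(|b|)$. Then $\|a-a_1\|_\infty\le L$ and $\varphi(|a_1|)\le1/L$, and the same holds for $b$. Thus
\begin{equation}\label{cut}
|\langle b,Ea\rangle|\le C(m)L\delta+|\langle b_1,\Theta^ma_1\rangle|+|\langle b_1,\Phi_x^ma_1\rangle| .
\end{equation}
Let $a_1=v_a|a_1|$ and $b_1=v_b|b_1|$ be the polar decompositions. The elements $\alpha=|a_1|^{1/2}$ and $\beta=|b_1|^{1/2}$ lie in $Q_\varphi$, and so
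$$\langle b_1,x_J^*a_1y_J\rangle=\langle\alpha v_a^*x_Jv_b\beta,\ \alpha y_J\beta\rangle .$$
The Cauchy--Schwarz inequality and \eqref{kms} give
\begin{equation}\label{cs}
|\langle b_1,\Theta^ma_1\rangle|^2\le e^{-r}\big\langle|b_1^*|,\Phi_x^m(|a_1^*|)\big\rangle\ \big\langle|b_1|,\Phi_y^m(|a_1|)\big\rangle .
\end{equation}
If $h\in Q_\varphi$ is positive, then $|\langle k,h\rangle|\le\|k\|_\infty\varphi(h)$ for all $k\in Q$. By (C2), the projection of $h$ onto $\C p\oplus K$ therefore has norm at most $C\varphi(h)$. By (C1), for positive $h,h'\in Q_\varphi$,
$$|\langle h',\Gamma^mh\rangle|\le C\varphi(h)\varphi(h')+q^{2m}\|h\|_\varphi\|h'\|_\varphi ,$$
and likewise for $\Gamma'$. Recall that $\|a_1^*\|_\varphi^2=e^r\|a_1\|_\varphi^2$ and $\varphi(|a_1^*|)=e^r\varphi(|a_1|)$. With \eqref{powers} and \eqref{cs} we get
$$|\langle b_1,\Theta^ma_1\rangle|\le q^{2m}+CL^{-2}+C(m)\delta .$$
The same bound holds with $\Phi_x$ in place of $\Theta$. We conclude from \eqref{powers} and \eqref{cut}, by choosing first $L$ large and then $\delta$ small.
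\end{proof}

\begin{claim}\label{claim3}
Put $v=\Theta^m(pp')\in pQ_\varphi p'$. If $\delta$ is small enough, depending on $m$, then
$$\|vy-xv\|_\av+\|vy^*-x^*v\|_\av\le\delta_1,\qquad\text{where }\delta_1=C|q|^m\delta+C(m)\varepsilon .$$
\end{claim}
\begin{proof}[Proof of Claim]
For $a\in Q_\varphi$ we have
\begin{align*}
\Theta(x_ja)-qx_j\Theta(a)&=\frac1n\sum_i(x_i^*x_j-qx_jx_i^*)\,ay_i,\\
\big(\Theta(ay_j)-q\Theta(a)y_j\big)^*&=\frac1n\sum_i(y_i^*y_j^*-qy_j^*y_i^*)\,a^*x_i .
\end{align*}
By (C3)(c), both tuples have $\|\cdot\|_\av$-norm at most $C\varepsilon\|a\|_\varphi$. The same is true when $x_j$ and $y_j$ are replaced by their adjoints. Applying this $m$ times, starting from $a=pp'$, we get
$$\big\|\Theta^m(pp'y-xpp')-q^m(vy-xv)\big\|_\av\le C(m)\varepsilon .$$
Now $pp'y_j-xpp'$ evaluated at the index $j$ equals $p\xi_jp'$, and $\Theta(p\xi_jp')=\Theta(\xi_j)$. Each $\xi_j$ is orthogonal to $K$, and $\sum_j|\langle p,\xi_j\rangle|^2=\sum_j|\langle p,y_j\rangle|^2\le2$. So $\|\Gamma^m\xi\|_\av\le q^{2m}\delta+2\varepsilon$ by (C1), and $\|\Theta^m\xi\|_\av\le4q^{2m}\delta+2\varepsilon$ by Claim \ref{claim2}. Dividing by $|q|^m$ gives the first estimate. By (C2) and \eqref{kms}, the $\xi_j^*$ are also orthogonal to $K$, and the second estimate follows in the same way.
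\end{proof}

We now replace $v$ by a unitary. We may assume that $\delta_1\geq\varepsilon$. Since $\|\Theta(a)\|_\infty\le(1+C\delta)\|a\|_\infty$, we have $\|v\|_\infty\le2$ for small $\delta$. By the estimate on $E$, \eqref{powers} and Claim \ref{claim1}, we also have $\|v-p'\|_\varphi\le C(m)\delta$.

Claim \ref{claim3} gives $\|v^*vy-yv^*v\|_\av\le C\delta_1$ and $\|vv^*x-xvv^*\|_\av\le C\delta_1$. By (C3)(a) and (b), it follows that
$$\|(\Gamma'-1)(v^*v)\|_\varphi+\|(\Gamma-1)(vv^*)\|_\varphi\le C\delta_1 .$$
So there are scalars $\lambda,\mu>0$, within $C(m)\delta$ of $1$, such that
$$\|v^*v-\lambda^2p'\|_\varphi+\|vv^*-\mu^2p\|_\varphi\le C\delta_1 .$$
Since $Q_\varphi$ is finite, $v=u'|v|$ for some $u'\in\cU(Q_\varphi)$. Then $\|v-\lambda u'p'\|_\varphi\le C\delta_1$ and $\|\lambda^2u'p'u'^*-\mu^2p\|_\varphi\le C\delta_1$. As in Claim \ref{claim1}, the latter gives $\|u'p'u'^*-p\|_\varphi\le C\delta_1$. Therefore $\|u'yu'^*-x\|_\av\le C\delta_1$, and so $d_n(u')\le C\delta_1$. Applying Claim \ref{claim1} to $u'$, we conclude that
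$$d(u')\le C|q|^m\delta+C(m)\varepsilon,\qquad\|(u'-1)p'\|_\varphi\le C(m)\delta .$$

Fix $m$ such that $C|q|^m\le1/4$ in this inequality. If $d(u)\le\delta$, then $d_n(u)\le\delta$ for every $n$, so we can take $\varepsilon$ as small as we like. We have thus found $\delta_*>0$ with the following property: whenever $d(u)\le\delta\le\delta_*$, there is $u_1\in\cU(Q_\varphi)$ with $d(u_1)\le\delta/2$ and $\|(u_1-u)p'\|_\varphi\le C(m)\delta$.

By Claim \ref{claim1}, the hypothesis of the lemma gives $d(u)\le\delta_*$ for suitable $\delta_0$ and $n_0$. Iterating, we get unitaries $u_i$ such that $d(u_i)\to0$ and $u_ip'$ converges strongly to some $w\in Q_\varphi$. Then $w^*w=p'$ and $wc'_jw^*\in K$ for all $j$, and $ww^*=p$ by Claim \ref{claim1}. Lemma \ref{unique lemma} finishes the proof.
\end{proof}

Membership of the centralizer of an ultrapower cannot be tested coordinatewise at a fixed rate. For this reason we need a version of Lemma \ref{key lemma1} for elements of $Q(1)$. Assume now that $\varphi$ is a state, that $\varphi(p)=\varphi(p')$, and that $K$ has a frame $(c_j)$. With $c=(c_1,\dots,c_n)$ and $y=(c'_1,\dots,c'_n)$, put
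$$F_n(v)=\|v^*v-p'\|_\varphi+\|vv^*-p\|_\varphi+\|(\Phi_c-q)(vyv^*)\|_\av .$$

\begin{lem}\label{window lemma}
There are $\delta>0$ and $n_1\in\N$, depending only on $q$, $(C_R)$, $\varphi(p)$ and the frequencies of the frames, with the following property. If $F_n(v)<\delta$ for some contraction $v\in Q(1)$ and some $n\ge n_1$, then $K$ and $K'$ are conjugate.
\end{lem}
\begin{proof}
We rescale $\varphi$ so that $\varphi(p)=1$. The symbol $\approx$ means that the difference, measured by $|\cdot|$, $\|\cdot\|_\varphi$ or $\|\cdot\|_\av$, is bounded by a quantity which depends only on the listed data and tends to $0$ with $\delta+n^{-1/2}$.

We have $pv\approx v\approx vp'$. The tuple $x=e_K(vyv^*)$ lies in $K(|s|+2)$ and is $C$-Bessel, and $x\approx vyv^*$ by (C3)(b). Hence $xv\approx vy$, $v^*x\approx yv^*$ and $\|x\|_\av\approx1$. For $t\in\R$, put
$$x^t=e^{-\ri st}\sigma_t^\varphi(x),\qquad w_t=\sigma_t^\varphi(v)v^* .$$
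Uniformly in $t$, we have $\|w_t\|_\varphi\approx1$ and $x^tw_t\approx\sigma_t^\varphi(v)yv^*\approx w_tx$. By (C3)(a) and (b),
$$\langle x^t,x\rangle_\av\,\Gamma w_t\approx\Phi_{x^t,x}(w_t)\approx\Phi_{x^t}(1)w_t\approx w_t .$$
So $\|\Gamma w_t\|_\varphi\approx\|w_t\|_\varphi$, and (C1) gives $|\varphi(w_t)|\approx1$.

Now $\varphi(w_t)=\langle\Delta_\varphi^{\ri t}v^*,v^*\rangle$, and the spectral measure of the vector $v^*$ has total mass $\approx1$. By Wiener's lemma, this measure has an atom of mass $\approx1$. Hence $v\approx v'$ for some contraction $v'\in pQ[r]p'$ with $|r|\le1$. Moreover $e^r=\varphi(v'v'^*)/\varphi(v'^*v')\approx1$.

Equip $Q\otimes\bM_2$ with the functional $\varphi\oplus e^r\varphi$. Then $v'\otimes e_{12}$ lies in the centralizer, so its polar part extends to a unitary $u$ in the centralizer. We have $u(p'\otimes e_{22})\approx v'\otimes e_{12}$. Thus $d_n(u)\approx0$ for the chaoses $K\otimes e_{11}$ and $K'\otimes e_{22}$, and they are conjugate by Lemma \ref{key lemma1}. Their supports then have the same mass, which forces $r=0$. So the conjugating element is $w\otimes e_{12}$ with $w\in Q_\varphi$.
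\end{proof}

\begin{prop}\label{path prop}
Let $D$ be a von Neumann algebra with a faithful normal state $\psi$. Let $(\alpha_t)_{t\in[0,1]}$ be a pointwise strongly continuous path of $\psi$-preserving automorphisms with $\alpha_0=\id$. Then every $q$-chaos $K$ on a corner $pD^\omega p$ is conjugate to $\alpha_1^\omega(K)$.
\end{prop}
\begin{proof}
Let $(c_j)$ be a frame of $K$. Every sequence $\mathbf t=(t_k)$ in $[0,1]$ gives a state preserving automorphism $\alpha_{\mathbf t}=(\alpha_{t_k})_\omega$ of $D^\omega$. Let $F_n^{\mathbf t}$ be the function $F_n$ for the pair $K$, $\alpha_{\mathbf t}(K)$ and the frames $(c_j)$, $(\alpha_{\mathbf t}(c_j))$. The constants $\delta$ and $n_1$ of Lemma \ref{window lemma} do not depend on $\mathbf t$. If $w$ conjugates $\alpha_{\mathbf t}(K)$ to $K$, then $F_n^{\mathbf t}(w)\le Cn^{-1/2}$ by (C3)(b). Fix $n\ge n_1$ with $Cn^{-1/2}<\delta/2$.

Choose representatives $(p_k)$ and $(c^k)$ of $p$ and $(c_1,\dots,c_n)$ with uniformly bounded norm and spectral support. Let $f_k(t)$ be the infimum, over all contractions $v\in D(1)$, of
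$$\|v^*v-\alpha_t(p_k)\|_\psi+\|vv^*-p_k\|_\psi+\big\|(\Phi_{c^k}-q)(v\alpha_t(c^k)v^*)\big\|_\av .$$
By \eqref{window}, this expression is continuous in $t$, uniformly in $v$. So each $f_k$ is continuous.

Suppose that $\lim_\omega f_k(t_k)<\delta$. Almost minimizers then give a contraction $v\in D^\omega(1)$ with $F_n^{\mathbf t}(v)<\delta$. By Lemma \ref{window lemma}, some $w$ in the centralizer conjugates $\alpha_{\mathbf t}(K)$ to $K$. Since $w$ lifts to contractions in $D(1)$, we get $\lim_\omega f_k(t_k)\le F_n^{\mathbf t}(w)<\delta/2$.

In particular, there is no sequence $\mathbf t$ with $\lim_\omega f_k(t_k)=\delta/2$. Taking $w=p$ shows that $\lim_\omega f_k(0)<\delta/2$. By the intermediate value theorem, $\lim_\omega f_k(1)<\delta/2$, and the previous paragraph gives the conclusion.
\end{proof}

\subsection*{A lemma for cocycles}

Let $N=\Gamma_{q'}(H'_\R,U'_t)\dpr$ for any $q'\in(-1,1)$, acting on $\cF=\cF_{q'}(H')$. Let $\widetilde N$ be as in Lemma \ref{ec lemma}, and write $\psi$ for all the vacuum states. For $J\subset\N$, let $N_J\subset\widetilde N$ be the subalgebra generated by the copies of $H'_\R$ with index in $J$. We denote the $\psi$-preserving expectation onto $N_J$ by $E_J$, and its Jones projection by $e_J$. Then $e_Je_{J'}=e_{J\cap J'}$. We write $a^{(i)}\in N_i$ for the copy of $a\in N$, and $X_{ij}\in N_{ij}$ for the copy of $X\in N_{12}$. The same notation is used for vectors, in tensor products and in ultraproducts. Permutations of the copies act by state preserving automorphisms.

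Let $e\in\B(\C\oplus\ell^2)$ be the projection onto $\C$, and put $f=1-e$.

\begin{lem}\label{key lemma2}
Let $p\in(N^\omega)_\psi$ be a nonzero projection. Suppose that $u\in(N_{12}^\omega)_\psi$ satisfies
$$u^*u=p^{(2)},\qquad uu^*=p^{(1)},\qquad u_{12}u_{23}=u_{13}.$$
Then there are positive injective Hilbert--Schmidt operators $h_k$ on $\ell^2$, with $\lim_\omega\Tr(h_k^2)=\psi(p)$, and an element $W$ in the centralizer of
$$\big(N\ovt\B(\C\oplus\ell^2),\ \psi\otimes\Tr((1\oplus h_k^2)\,\cdot\,)\big)^\omega$$
such that $WW^*=p\otimes e$, $W^*W=1\otimes f$ and $(u\otimes e)W^{(2)}=W^{(1)}$.
\end{lem}
\begin{proof}
For $i\ne j$, the map $V_{ij}\colon a\Omega\otimes b\Omega\mapsto a^{(i)}b^{(j)}\Omega$ is an isometry on $\cF\otimes\cF$. For $X\in N_{12}$, let $Z_X\in\B(\cF)$ be given by $(Z_X\zeta)^{(1)}=e_1X\zeta^{(2)}$. We first check that
\begin{equation}\label{kernel}
e_{13}X_{12}Y_{23}\Omega=V_{13}(Z_X\otimes1)V_{12}^*Y\Omega\qquad(X,Y\in N_{12}).
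\end{equation}
By \eqref{ccr}, a polynomial $X$ in the generators is a sum of products in which all creation operators stand to the left of all annihilation operators. Such a product adds letters of the first copy only on the left of a word. So the left hand side of \eqref{kernel} lies in the range of $V_{13}$, and by density this holds for all $X$. For $a,b\in N$ we have $E_{23}(X^*a^{(1)})=E_2(X^*a^{(1)})$, and hence
$$\langle a^{(1)}b^{(3)}\Omega,X_{12}Y_{23}\Omega\rangle=\langle V_{23}(Z_X^*a\Omega\otimes b\Omega),Y_{23}\Omega\rangle .$$
This proves \eqref{kernel}.

Represent $u$ by contractions $u_k$ and $p$ by projections $p_k$. We write $\approx$ when the norm of the difference tends to $0$ along $\omega$. Put $b_k=V_{12}^*u_k\Omega\in\cF\otimes\cF$. The cocycle identity and \eqref{kernel} give $u_k\Omega\approx V_{12}(Z_{u_k}\otimes1)b_k$. Therefore
\begin{equation}\label{fixed}
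(Z_{u_k}\otimes1)b_k\approx b_k,\qquad u_k\Omega\approx V_{12}b_k .
\end{equation}

Let $\mathrm{HS}$ be the space of Hilbert--Schmidt operators on $\C\oplus\ell^2$. We identify the second tensor factor $\cF$ with the row space $e\,\mathrm{HS}f$. Then $b_k$ is a vector in $\cF\otimes\mathrm{HS}$, which is the standard form of $N\ovt\B(\C\oplus\ell^2)$. Let $b_k=W_k|b_k|=|b_k^*|W_k$ be its polar decomposition. We compute the two absolute values.

Since $u_k$ is a contraction, the first relation in \eqref{fixed} implies
\begin{equation}\label{intertwine}
(u_k\otimes e)b_k^{(2)}\approx b_k^{(1)},\qquad (u_k^*u_k\otimes e)b_k^{(2)}\approx b_k^{(2)} .
\end{equation}
So the functionals defined by $b_k^{(1)}$ and $b_k^{(2)}$ for the right action of $\widetilde N\ovt\B(\C\oplus\ell^2)$ are asymptotically equal in norm. The Powers--St\o rmer inequality gives $|b_k|^{(1)}\approx|b_k|^{(2)}$. The first two copies of $\cF\ominus\C\Omega$ are orthogonal. Hence $|b_k|\approx\Omega\otimes h_k$ with $h_k=fh_kf\ge0$. After a small perturbation, $h_k$ is injective on $\ell^2$. Note that $\Tr(h_k^2)\approx\|b_k\|^2\approx\psi(p)$.

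By the second relation in \eqref{fixed}, the functional $a\mapsto\langle b_k,(a\otimes e)b_k\rangle$ on $N$ is asymptotically equal in norm to $a\mapsto\psi(u_k^*a^{(1)}u_k)$. Since $u$ lies in the centralizer, it is also asymptotically equal to $p_k\psi p_k$. The Powers--St\o rmer inequality now gives $|b_k^*|\approx p_k\Omega\otimes e\approx\Omega p_k\otimes e$.

Put $\eta_k=\Omega\otimes(1\oplus h_k)$ and $W'_k=(p_k\otimes e)W_k$. We have shown that
$$W'_k\eta_k\approx b_k\approx\eta_kW'_k .$$
So $W=(W'_k)_\omega$ lies in the centralizer. We have $WW^*\le p\otimes e$ and $W^*W\le1\otimes f$. All four elements have mass $\psi(p)$, so both inequalities are equalities. Finally, \eqref{intertwine} gives $(u\otimes e)W^{(2)}=W^{(1)}$.
\end{proof}

\section{Proofs of Main Theorem and Corollary}

Both statements follow from the next theorem, which describes all chaoses in the ultrapower.

\begin{thm}\label{chaos thm}
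Let $N=\Gamma_{q'}(H'_\R,U'_t)\dpr$, with vacuum state $\psi$. Assume that $U'$ is essential, or that $q'=0$ and $\dim H'_\R\ge2$. Let $p\in(N^\omega)_\psi$ be a nonzero projection and let $K$ be a $q$-chaos on $pN^\omega p$, where $0<|q|<1$.

Then $q=q'$, and there is an isometry $w\in N^\omega$ such that $ww^*=p$, $\psi(w\,\cdot\,w^*)=\psi(p)\psi$ and $w^*Kw=H'_{U',\omega}$.
\end{thm}
\begin{proof}
Let $(c_j)$ be a frame of $K$, of frequency $s$. By Lemmas \ref{extension lemma} and \ref{ec lemma}, the sequence $(c_j^{(i)})_j$ is a frame of a $q$-chaos $K_i$ on $p^{(i)}\widetilde N^\omega p^{(i)}$. For $i=1$ it is also a frame of a $q$-chaos on $p^{(1)}N_{12}^\omega p^{(1)}$, which is contained in $K_1$.

The rotations of $H'_\R\oplus H'_\R$ by the angles $\pi t/2$ give a path $(\alpha_t)$ of automorphisms of $N_{12}$ with $\alpha_1(a^{(1)})=a^{(2)}$. By Proposition \ref{path prop}, there is $u\in(N_{12}^\omega)_\psi$ such that $u^*u=p^{(2)}$, $uu^*=p^{(1)}$ and $uc_j^{(2)}u^*\in K_1$ for all $j$. Lemma \ref{unique lemma} gives $uK_2u^*=K_1$, and by symmetry $u_{ij}K_ju_{ij}^*=K_i$ for all $i\neq j$. By the uniqueness in the same lemma, $u_{12}u_{23}=\zeta u_{13}$ for a scalar $\zeta$ of modulus one. Replacing $u$ by $\overline\zeta u$, we may assume that $\zeta=1$.

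Take $h_k$ and $W$ as in Lemma \ref{key lemma2}. Let $\rho_k$ be the state on $\B(\ell^2)$ with density proportional to $h_k^2$, and put
\begin{gather*}
\cB=(\B(\ell^2),\rho_k)^\omega,\qquad\cQ_1=(N_1\ovt\B(\ell^2),\psi\otimes\rho_k)^\omega,\\
(\cQ,\phi)=(\widetilde N\ovt\B(\ell^2),\psi\otimes\rho_k)^\omega .
\end{gather*}
Since $(u_{1i}\otimes e)W^{(i)}=W^{(1)}$ for all $i\ge2$, the space
$$L=W^{(i)*}(K_i\otimes e)W^{(i)}$$
does not depend on $i$. Thus $L$ is a $q$-chaos on $\cQ$ which is invariant under all permutations of the copies. It has a frame $(\widehat c_j)$ in $\cQ_1$, so its operator $\Gamma$ preserves $\rL^2(\cQ_1)$. We are going to compute $\Gamma$ on this subspace.

Let $z\in L\cap\cQ_1$ be a unit vector with compact spectral support such that $E_\cB(z)=0$. Its copies $z^{(i)}$ are orthonormal and lie in $L$. We apply (C3)(b) to the tuples $(z^{(2)},\dots,z^{(n+1)})$. By symmetry, we obtain
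$$\langle b,\Gamma a\rangle=\langle z^{(2)}b,az^{(2)}\rangle\qquad(a,b\in\cQ_1).$$
For tensors $\xi,\xi'$ of length $l$ and $\eta,\eta'$ of length $m$, the definition of the inner product of the Fock space gives
$$\langle\eta'^{(2)}\otimes\xi'^{(1)},\ \xi^{(1)}\otimes\eta^{(2)}\rangle=(q')^{lm}\langle\xi',\xi\rangle\langle\eta',\eta\rangle .$$
Put $\Lambda=\sum_{l,m}(q')^{lm}P_l\otimes P_m\otimes1$, with the convention $0^0=1$. This is a contraction on the $\rL^2$-space of $N\ovt N\ovt\B(\ell^2)$. Using leg notation in this tensor product, we get
\begin{equation}\label{crossing}
\langle b,\Gamma a\rangle=\lim_{k\to\omega}\big\langle(z_k)_{23}(b_k)_{13},\ \Lambda\big((a_k)_{13}(z_k)_{23}\big)\big\rangle\qquad(a,b\in\cQ_1).
\end{equation}
Here and below, $(z_k)$ is a representative with uniformly bounded spectral support.

Such a vector $z$ exists in $L[s]$. Indeed, $E_\cB(\widehat c_j)$ is the limit of the averages of the copies of $\widehat c_j$, so it lies in $L$. If all $\widehat c_j$ belonged to $\cB$, then $\Gamma$ would fix $N\otimes1$ pointwise, contradicting (C1). So we can take for $z$ a multiple of some $\widehat c_j-E_\cB(\widehat c_j)$.

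The second quantizations of the scalars in $(0,1)$ act on $\cQ_1$ by unital completely positive maps. Hence the projections $(P_l\otimes1)_\omega$ preserve $\rL^2(\cQ_1)$. They decompose this space according to a length $l\in\{0,1,2,\dots,\infty\}$, where $\infty$ stands for the common kernel. These projections commute with the modular group and, by \eqref{crossing}, with $\Gamma$. Replacing $z$ by one of its components, we may therefore assume that $z$ has a definite length $l$, with $1\le l\le\infty$. It still belongs to $\cQ_1$ by (C2).

We now apply \eqref{crossing} four times.

First take $a=1$ and $b\in\cB$. This gives $E_\cB(z^*z)=1$. Consequently the vectors $(z_k)_{13}(z_k)_{23}$ and $(z_k)_{23}(z_k)_{13}$ have norm tending to $1$.

Next take $a=b=z$. Asymptotically, $(z_k)_{13}(z_k)_{23}$ has length $l$ in each of the first two legs. Hence
$$|q|=|\langle z,\Gamma z\rangle|\le|q'|^{l^2},$$
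where the right hand side is $0$ if $l=\infty$. So $q'\neq0$ and $l<\infty$.

Then take $a=b=y$, where $y=W_{q'}(\eta)\otimes1$ and $\eta\in H'_{U',\omega}$ is a unit vector with compact spectral support. Since $y_{13}$ commutes with $z_{23}$, we get $\langle y,\Gamma y\rangle=(q')^l$. As $y$ is orthogonal to $1$, (C1) yields
$$|q'|^l\le|q|\le|q'|^{l^2}.$$
Thus $l=1$ and $|\langle y,\Gamma y\rangle|=|q'|=|q|$. By (C1) again, this forces $y\in L$ and $q'=q$.

Finally, we can now use $y$ in place of $z$ in \eqref{crossing}. This shows that $\Gamma=(\Psi_q\otimes1)_\omega$ on $\rL^2(\cQ_1)$.

In particular $\Gamma$ fixes $\cB$ pointwise, so $\cB=\C$ by (C1). It follows that the largest eigenvalue of the density of $\rho_k$ tends to $1$. Otherwise, sums of rank one eigenprojections of $h_k$ would give a nontrivial projection in $\cB$. So $f$ is represented by rank one eigenprojections of the $h_k$. The ultraproduct in Lemma \ref{key lemma2} is then $N^\omega\otimes\bM_2$ with the functional $\psi\oplus\psi(p)\psi$, and $\cQ_1=N^\omega$. We have $W=w\otimes e_{12}$, where $w$ is an isometry with $ww^*=p$ and $\psi(w\,\cdot\,w^*)=\psi(p)\psi$. Moreover
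$$w^*Kw=L\cap\rL^2(\cQ_1)=\rL^2(N^\omega)\cap\ker((\Psi_q)_\omega-q)=H'_{U',\omega}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Main Theorem]
Let $\varphi$ and $\psi$ be the vacuum states of $M$ and $N$, and put $\chi=\varphi^\omega\circ\theta^{-1}$. The factors $M$ and $N$ have the same type. We claim that there is an isometry $v\in N^\omega$ such that
$$p:=vv^*\in(N^\omega)_\psi\qquad\text{and}\qquad\psi(v\,\cdot\,v^*)=\psi(p)\chi .$$
In type $\rm II_1$ we take $v=1$, and in type $\rm III_1$ the states $\chi$ and $\psi$ are unitarily conjugate. In type $\rm III_\lambda$, both modular groups have period $t_0=2\pi/|\log\lambda|$, so $[D\chi:D\psi]_{t_0}$ is a scalar. We can therefore choose $\gamma\in(0,1]$ such that the modular group of $\psi\oplus\gamma\chi$ on $N^\omega\otimes\bM_2$ has period $t_0$. Its centralizer is a finite factor \cite[Th\'eor\`eme 4.2.6]{Co72}. In this factor $e_{22}$ is equivalent to a subprojection of $e_{11}$, which proves the claim.

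The isomorphism $\Ad v\circ\theta\colon M^\omega\to pN^\omega p$ preserves the states. By Proposition \ref{fock prop}, it maps $H_{U,\omega}$ onto a $q$-chaos. Theorem \ref{chaos thm} gives $q=q'$ and an isometry $w$ with range projection $p$. Then $u=w^*v$ is a unitary, and $\Ad u\circ\theta$ is state preserving. Its implementation on the $\rL^2$-spaces restricts to a unitary $V\colon H_{U,\omega}\to H'_{U',\omega}$. This unitary intertwines the modular groups and the modular conjugations, so it comes from an equivalence of the real representations. Since the states are faithful, we get $u\theta(W_q(\xi))u^*=W_q(V\xi)$ for all $\xi$ with compact spectral support. These elements generate $\Gamma_q((H_\R)_{U,\omega},U_\omega)\dpr$.
\end{proof}

\begin{proof}[Proof of Corollary]
(1) By symmetry we may assume that $q\neq0$. The Main Theorem gives $q=q'$ and $\sigma(U_\omega)=\sigma(U'_\omega)$. We have $\sigma(U_\omega)=\sigma(U)$, because $H\subset H_{U,\omega}$ and the functional calculus for $C_0(\R)$ acts coordinatewise. The same holds for $U'$.

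(2) The proof of the Main Theorem uses the assumption on $U'$ only through Theorem \ref{chaos thm}. So it also applies when $q'=0$ and $\dim H'_\R\ge2$, and in that case it gives $q=0$, a contradiction.
\end{proof}

\section{Remark on the converse}\label{section:converse}

By \cite{Da15}, von Neumann algebras with a faithful normal state form an axiomatizable class of metric structures in a separable language, and the model theoretic ultraproduct is the Ocneanu ultraproduct. Two such pairs are \emph{elementarily equivalent} if they have the same first order theory. For $\rm II_1$ factors with their traces, this is the usual notion. Under the continuum hypothesis, elementarily equivalent separable structures have isomorphic ultrapowers with respect to $\omega$ \cite{FHS10}.

The Corollary remains true if isomorphism of ultrapowers is replaced by elementary equivalence. Indeed, the continuum hypothesis can be forced without adding reals, and this changes neither the theories of separable structures nor the conclusions of the Corollary. We now show that, generically, the theory contains no further information.

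Fix an infinite dimensional separable real Hilbert space $H_\R$ and a nonempty closed symmetric set $\Sigma\subset\R$. Let $\mathrm{Rep}_\Sigma$ be the set of essential representations on $H_\R$ with spectrum $\Sigma$, with the topology of strong convergence, uniformly on compact subsets of $\R$. The condition $\sigma(U)\subset\Sigma$ is closed. For $g\in C_0(\R)$, the condition that $g(\log A)$ has rank at least $n$ is open. So $\mathrm{Rep}_\Sigma$ is a $G_\delta$ set in the space of all representations, and it is Polish.

\begin{thm}
There are comeager sets $\mathcal G_{q,\Sigma}\subset\mathrm{Rep}_\Sigma$ with the following property. Let $q\neq0$, $U\in\mathcal G_{q,\Sigma}$ and $U'\in\mathcal G_{q',\Sigma'}$. Then $\Gamma_q(H_\R,U_t)\dpr$ and $\Gamma_{q'}(H_\R,U'_t)\dpr$, with their vacuum states, are elementarily equivalent if and only if $q=q'$ and $\Sigma=\Sigma'$.
\end{thm}
\begin{proof}
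By the Corollary, it suffices to show that for fixed $q$ and $\Sigma$ the theory is constant on a comeager set.

Let $(\xi_i)$ be dense in $H_\R$, and put $s_i(U)=W_q(\sqrt2(1+A^{-1})^{-1/2}\xi_i)$. These selfadjoint elements generate the algebra. By the Wick formula, the joint moments of their translates under the modular group are continuous functions of $U$. Let $a(U)$ be a non-commutative polynomial in the $s_i(U)$ with coefficients in $\mathbf Q+\ri\mathbf Q$. Its norm is a limit of roots of moments, so it is a Borel function of $U$. The countably many elements $a(U)/\max(1,\|a(U)\|_\infty)$ are $\ast$-strongly dense in the unit ball. The values of atomic formulas at these elements are obtained from the above moments by integration, continuous operations and limits, so they are Borel as well. Quantifiers can be restricted to this countable set. Hence the value of every sentence is a Borel function of $U$, and it is invariant under conjugation by $\mathcal O(H_\R)$.

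Every orbit of this action is dense. Indeed, given $U,V\in\mathrm{Rep}_\Sigma$, take $S_k$ as in Lemma \ref{weyl lemma}. If $O_k\in\mathcal O(H_\R)$ agrees with $S_k$ on the first $k$ vectors of a basis, then $O_k^*UO_k\to V$. By the topological zero-one law \cite[Theorem 8.46]{Ke95}, the value of each sentence is constant on a comeager set. We intersect these sets over a countable dense set of sentences.
\end{proof}

\begin{thebibliography}{BCKW22}

\bibitem[AH12]{AH12} H. Ando and U. Haagerup, \textit{Ultraproducts of von Neumann algebras.} J. Funct. Anal. {\bf 266} (2014), 6842--6913.

\bibitem[BCKW22]{BCKW22} M. Borst, M. Caspers, M. Klisse and M. Wasilewski, \textit{On the isomorphism class of $q$-Gaussian $\rm C^*$-algebras for infinite variables.} Proc. Amer. Math. Soc. {\bf 151} (2023), 737--744.

\bibitem[BCI15]{BCI15} R. Boutonnet, I. Chifan and A. Ioana, \textit{$\rm II_1$ factors with nonisomorphic ultrapowers.} Duke Math. J. {\bf 166} (2017), 2023--2051.

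\bibitem[BKS96]{BKS96} M. Bo\.zejko, B. K\"ummerer and R. Speicher, \textit{$q$-Gaussian processes: non-commutative and classical aspects.} Comm. Math. Phys. {\bf 185} (1997), 129--154.

\bibitem[BS90]{BS90} M. Bo\.zejko and R. Speicher, \textit{An example of a generalized Brownian motion.} Comm. Math. Phys. {\bf 137} (1991), 519--531.

\bibitem[Ca22]{Ca22} M. Caspers, \textit{On the isomorphism class of $q$-Gaussian $\rm W^*$-algebras for infinite variables.} C. R. Math. Acad. Sci. Paris {\bf 361} (2023), 1711--1716.

\bibitem[CIKE22]{CIKE22} I. Chifan, A. Ioana and S. Kunnawalkam Elayavalli, \textit{An exotic $\rm II_1$ factor without property Gamma.} Geom. Funct. Anal. {\bf 33} (2023), 1243--1265.

\bibitem[Co72]{Co72} A. Connes, \textit{Une classification des facteurs de type $\rm III$.} Ann. Sci. \'Ecole Norm. Sup. {\bf 6} (1973), 133--252.

\bibitem[Da15]{Da15} Y. Dabrowski, \textit{Continuous model theories for von Neumann algebras.} J. Funct. Anal. {\bf 277} (2019), 108308.

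\bibitem[DT25]{DT25} C. Ding and H. Tan, \textit{Structural and non-isomorphism results for $q$-Araki--Woods factors.} Preprint 2025. \texttt{arXiv:2509.21636}

\bibitem[DY26]{DY26} C. Ding and Z. Yang, \textit{Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables.} Preprint 2026. \texttt{arXiv:2609.07052}

\bibitem[FHS10]{FHS10} I. Farah, B. Hart and D. Sherman, \textit{Model theory of operator algebras II: model theory.} Israel J. Math. {\bf 201} (2014), 477--505.

\bibitem[FHS11]{FHS11} I. Farah, B. Hart and D. Sherman, \textit{Model theory of operator algebras III: elementary equivalence and $\rm II_1$ factors.} Bull. Lond. Math. Soc. {\bf 46} (2014), 609--628.

\bibitem[GH21]{GH21} I. Goldbring and C. Houdayer, \textit{Existentially closed $\rm W^*$-probability spaces.} Math. Z. {\bf 301} (2022), 3787--3816.

\bibitem[GS12]{GS12} A. Guionnet and D. Shlyakhtenko, \textit{Free monotone transport.} Invent. Math. {\bf 197} (2014), 613--661.

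\bibitem[Hi02]{Hi02} F. Hiai, \textit{$q$-deformed Araki--Woods algebras.} Operator algebras and mathematical physics (Constan\c ta, 2001), 169--202, Theta, Bucharest, 2003.

\bibitem[Ho08]{Ho08} C. Houdayer, \textit{Free Araki--Woods factors and Connes' bicentralizer problem.} Proc. Amer. Math. Soc. {\bf 137} (2009), 3749--3755.

\bibitem[HI20]{HI20} C. Houdayer and Y. Isono, \textit{Connes' bicentralizer problem for $q$-deformed Araki--Woods algebras.} Bull. Lond. Math. Soc. {\bf 52} (2020), 1010--1023.

\bibitem[HM25]{HM25} C. Houdayer and A. Marrakchi, \textit{Selfless $\rm W^*$-probability spaces and Connes' bicentralizer problem.} Preprint 2025. \texttt{arXiv:2511.11409}

\bibitem[HM26]{HM26} C. Houdayer and A. Marrakchi, \textit{The classification of flows on $\rm II_1$ factors and Connes' bicentralizer problem.} Preprint 2026. \texttt{arXiv:2609.11462}

\bibitem[Is26]{Is26} Y. Isono, \textit{A boundary approach to rigidity of $q$-Araki--Woods factors.} Preprint 2026. \texttt{arXiv:2610.27520}

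\bibitem[Ke95]{Ke95} A. S. Kechris, \textit{Classical descriptive set theory.} Graduate Texts in Mathematics, {\bf 156}. Springer-Verlag, New York, 1995.

\bibitem[KSW23]{KSW23} M. Kumar, A. Skalski and M. Wasilewski, \textit{Full solution of the factoriality question for $q$-Araki--Woods von Neumann algebras via conjugate variables.} Comm. Math. Phys. {\bf 402} (2023), 157--167.

\bibitem[Ne13]{Ne13} B. Nelson, \textit{Free monotone transport without a trace.} Comm. Math. Phys. {\bf 334} (2015), 1245--1298.

\bibitem[Oc85]{Oc85} A. Ocneanu, \textit{Actions of discrete amenable groups on von Neumann algebras.} Lecture Notes in Mathematics, {\bf 1138}. Springer-Verlag, Berlin, 1985.

\bibitem[Pe26]{Pe26} J. Peterson, \textit{On ultraproduct approximations and property $\rm(T)$ factors.} Preprint 2026. \texttt{arXiv:2605.16669}

\bibitem[Po05]{Po05} S. Popa, \textit{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups.} Invent. Math. {\bf 170} (2007), 243--295.

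\bibitem[Sh97]{Sh97} D. Shlyakhtenko, \textit{Free quasi-free states.} Pacific J. Math. {\bf 177} (1997), 329--368.

\bibitem[Sn03]{Sn03} P. \'Sniady, \textit{Factoriality of Bo\.zejko--Speicher von Neumann algebras.} Comm. Math. Phys. {\bf 246} (2004), 561--567.

\end{thebibliography}
\end{document}
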